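# The optimal number of function evaluations for escaping saddle points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flokas, Vlatakis-Gkaragkounis and Piliouras showed that $\tilde O(d\epsilon^{-2})$ function values suffice to find an $\epsilon$-second-order stationary point of a function with Lipschitz gradient and Hessian. We determine the complexity of this problem up to logarithmic factors. When $d$ and $1/\epsilon$ are polynomially related, it is
$$\tilde\Theta\big(\min\{d\,\epsilon^{-7/4},\ d^{4/3}\epsilon^{-3/2}\}\big).$$
We give an algorithm attaining this rate, and a matching lower bound for all randomized algorithms that use exact values and unrestricted queries.

## 1. Introduction

Let $f:\mathbb R^d\to\mathbb R$ have $\ell$-Lipschitz gradient and $\rho$-Lipschitz Hessian, and let $f(x_0)-\inf f\le\Delta$. A point $x$ is an *$\epsilon$-second-order stationary point* ($\epsilon$-SOSP) if
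$$\|\nabla f(x)\|\le\epsilon\quad\text{and}\quad\nabla^2f(x)\succeq-\sqrt{\rho\epsilon}\,I .$$
As in [1], the algorithm knows the parameters and receives exact values of $f$. We count only evaluations. Put
$$\kappa=\frac{\ell}{\sqrt{\rho\epsilon}},\qquad N=\frac{\Delta\sqrt\rho}{\epsilon^{3/2}},$$
and assume $\kappa,N\ge1$. Thus $\kappa N\propto\epsilon^{-2}$ and $\sqrt\kappa N\propto\epsilon^{-7/4}$.

### Previous results

| Method | Guarantee | Evaluations |
|---|---|---|
| Flokas et al. [1, Theorem 4] | SOSP | $\tilde O(d\kappa N)$ |
| Zhang and Gu [2] | SOSP | $\tilde O(d\sqrt\kappa N)$ |
| Cubic Newton [3] with finite differences | SOSP | $O(d^2N)$ |
| Doikov and Grapiglia [4]; Zhou, Sugiyama and Suzuki [5] | small gradient | $O(d^2+d^{3/2}N)$ |
| Adil et al. [6]; Chen et al. [7] (charging $d$ values per gradient) | small gradient | $\tilde O(d^2+d^{4/3}N)$, with no logarithm in [7] |

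For gradient oracles, $\Omega(\sqrt\kappa N)$ queries are necessary in sufficiently high dimension [5, 8, 9]. Wu et al. [10] show that $\Omega(d^{1/3}N)$ gradients are necessary when $\log N\lesssim d\lesssim N^{3/2}$ and $\ell$ is unrestricted. As lower bounds on function values, these fall short of the table by a factor $d$.

Xia and Yuan [11] prove that $\Omega(d\ell\Delta/\epsilon^2)$ exact values are necessary in high dimension, for a class without the Hessian assumption.

### New results

**Theorem 1.** Let $0<\delta\le1/2$ and $L=\log(2dN/\delta)$. There is an algorithm that returns an $\epsilon$-SOSP with probability at least $1-\delta$ using
$$O\Big(\min\big\{d\sqrt\kappa\,N L,\ \ d^2+d^{4/3}NL^{2/3}\big\}\Big)$$
function evaluations. The second bound does not require a Lipschitz gradient.

**Theorem 2.** There is an absolute constant $C$ with the following property. Fix an integer $a\ge1$. Let $d\ge d_0(a)$, $\kappa\ge1$ and $(\log d)^C\le N\le d^a$. Suppose a randomized algorithm returns a point with $\|\nabla f\|\le\epsilon$ with probability at least $2/3$ on every admissible $f$. Then its worst-case number of function evaluations is at least
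$$\frac{\min\{d\sqrt\kappa\,N,\ \ d^2+d^{4/3}N\}}{(\log d)^C}.$$
This remains true if each evaluation also returns one directional derivative chosen by the algorithm.

The first bound in Theorem 1 is the rate of [2]. To my knowledge, the second was previously available only for first-order stationarity. When $\ell=\rho=\Delta=1$, it improves all the SOSP bounds in the table for $1\ll d\ll\epsilon^{-3/4}$.

Theorem 2 is the main contribution, and I know of no earlier proof of either branch. Since an SOSP has a small gradient, it shows that Theorem 1 is optimal up to logarithms, jointly in $d,\ell,\rho,\Delta,\epsilon$, throughout the stated range. I have not optimized the logarithmic factors.

### Methods and credit

The algorithm combines lazy Hessians [12], preconditioning by a stale Hessian [6], and a Newton-or-negative-curvature loop as in [13].

The lower bound uses hidden chains from [14]. Gated workspaces, nested chains, and forking a sequence of tasks that share one matrix appear in [10, 11]. The use of the smallest Wishart eigenvalue to show that linear systems are hard is due to [15].

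The matrix arguments in [10, 15] rely on the conditional law of a Wishart matrix after full matrix-vector products. Scalar queries do not preserve that structure. We replace it with a volume argument (Lemma 4) and a reduction that turns many low-accuracy solves into one accurate eigenvalue estimate (Proposition 5).

### Conventions

Replacing $f$ by $\sqrt\rho\,\epsilon^{-3/2}f(x_0+\sqrt{\epsilon/\rho}\,x)$, we assume
$$x_0=0,\qquad\rho=\epsilon=1,\qquad\ell=\kappa,\qquad\Delta=N.$$
Norms of matrices and derivative tensors are operator norms. The letter $C$ denotes absolute constants, and $\mathsf T_j$ is the Chebyshev polynomial of degree $j$.

We use the following standard fact. If $0<\alpha<\beta$ and $0<\eta\le1/2$, there is a polynomial $r$ of degree $O(\sqrt{\beta/\alpha}\log(1/\eta))$ with $r(0)=1$ and $|r|\le\eta$ on $[\alpha,\beta]$.

## 2. The algorithm

Write $H=\nabla^2f(x)$. The second-order Taylor expansion of $f(x+u)$ has error at most $\|u\|^3/6$. Hence, for unit vectors $u,v$,
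$$\Big|\frac{f(x+hu)-f(x-hu)}{2h}-\langle\nabla f(x),u\rangle\Big|\le\frac{h^2}6,$$
$$\Big|\frac{f(x+hu+hv)-f(x+hu)-f(x+hv)+f(x)}{h^2}-u^\top Hv\Big|\le2h .$$
So, to any prescribed accuracy, a gradient or a Hessian-vector product costs $O(d)$ evaluations, and a Hessian costs $O(d^2)$.

**Lemma 3.** Suppose $f(x)-\inf f\le N$ and we know a symmetric $H_0$ with $\|H-H_0\|\le m$, where $m\ge1$. With $O(d\sqrt m\log(2dmN/\delta'))$ evaluations we obtain, with probability at least $1-\delta'$, one of the following:

* (a) a unit vector $v$ with $v^\top Hv\le-1/4$;
* (b) the correct conclusion that $H\succeq-I/2$, and a vector $u$ with $\|(H+I)u+\nabla f(x)\|\le1/8$.

*Proof.* If $\lambda_{\min}(H_0)<-2m$, the corresponding eigenvector gives (a). Otherwise $M=H_0+3mI\succeq mI$. For $\lambda\in\{1/4,1\}$ put
$$E_\lambda=M-H-\lambda I,\qquad K_\lambda=M^{-1/2}(H+\lambda I)M^{-1/2}=I-M^{-1/2}E_\lambda M^{-1/2}.$$
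Since $0\preceq E_\lambda\preceq4mI$, the spectrum of $K_\lambda$ lies in $[-3,1]$.

A known polynomial of degree $j$ in $K_\lambda$ can therefore be applied to a vector, to any prescribed accuracy, with $O(jd)$ evaluations. Indeed, the error amplification in Horner's rule is bounded by known quantities, so we can choose $h$ small enough.

*Curvature test.* Let $K=K_{1/4}$. Draw $\omega$ uniformly from the unit sphere and let $w=\mathsf T_j(I-2K)\omega$. Compute an approximation $\tilde w$ of $w$, and a number $\tau$ within $1/4$ of both $w^\top Kw$ and $\tilde w^\top K\tilde w$. If $\tau\le-1/2$, then $\tilde w^\top K\tilde w<0$, and normalizing $M^{-1/2}\tilde w$ gives (a).

Suppose $\lambda_{\min}(H)<-1/2$, with unit eigenvector $v$. Then $v^\top Mv\le4m$, so $\lambda_{\min}(K)\le-\gamma$ for $\gamma=1/(16m)$. With probability at least $1-\delta'$, the component of $\omega$ along a bottom eigenvector of $K$ has magnitude at least $\delta'/\sqrt d$. In that event
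$$w^\top Kw\le1-\gamma\,\mathsf T_j(1+2\gamma)^2\,\delta'^2/d\le-1$$
for a suitable $j=O(\sqrt m\log(2dm/\delta'))$, and the test gives (a). So if the test does not give (a), we conclude that $H\succeq-I/2$.

*Newton system.* Assume $H\succeq-I/2$. Then $M=H+I+E_1\preceq(1+8m)(H+I)$, so the spectrum of $K_1$ lies in $[1/(9m),1]$.

Let $G=\|M^{-1/2}\nabla f(x)\|$. If $G>0$, the step $-M^{-1}\nabla f(x)/G$ has $M$-norm $1$ and Euclidean norm at most $1$. It decreases $f$ by at least $G-1/2-1/6$. Hence $G\le N+1$.

Choose $r$ of degree $O(\sqrt m\log(2mN))$ with $r(0)=1$ and $|r|\le1/(64\sqrt m(N+1))$ on $[1/(9m),1]$. Set
$$p(t)=\frac{1-(1-t)r(t)}t,\qquad u=-M^{-1/2}p(K_1)M^{-1/2}\nabla f(x).$$
Then
$$(H+I)u+\nabla f(x)=E_1M^{-1/2}r(K_1)M^{-1/2}\nabla f(x),$$
which has norm at most $1/16$. A sufficiently accurate computation of $u$ gives (b). ∎

**Proof of Theorem 1.** Starting at $0$, repeatedly apply Lemma 3 with $\delta'=\delta/(97N)$. There are three cases.

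* In case (a), move to the better of $x\pm v/2$. This decreases $f$ by at least $1/32-1/48=1/96$.
* In case (b) with $\|u\|\le1/2$, return $x+u$. There the gradient has norm at most $1/8+\|u\|+\|u\|^2/2<1$, and the Hessian is at least $-I$.
* In case (b) with $\|u\|>1/2$, move to $x+tu$, where $t=1/(2\|u\|)<1$.

In the last case, put $e=(H+I)u+\nabla f(x)$. The quadratic Taylor model changes by
$$t\langle e,u\rangle-(t-t^2/2)\,u^\top(H+I)u-\tfrac12\|tu\|^2\le\tfrac1{16}-\tfrac18 .$$
So $f$ decreases by at least $1/16-1/48>1/96$.

Thus, with probability at least $1-\delta$, an SOSP is returned within $96N+1$ iterations. We stop after that many in any event. It remains to supply $H_0$.

Taking $H_0=0$ and $m=\kappa$ gives the first bound when $\kappa\le d^2$. For $\kappa>d^2$, the first bound follows from the second.

For the second bound, suppose $L\le d$ and take $m=\lceil(d/L)^{2/3}\rceil$. Every $m$ iterations, recompute $H_0$ as the current Hessian to accuracy $1/2$. Steps have length $1/2$, so $\|H-H_0\|\le m$ at every iterate. The total cost is
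$$O\big(d^2+d^2N/m+d\sqrt m\,NL\big)=O\big(d^2+d^{4/3}NL^{2/3}\big).$$
If $L>d$, compute the whole Hessian at every iterate and obtain (a) or (b) by linear algebra. This costs $O(d^2N)\le O(d^{4/3}NL^{2/3})$. ∎

## 3. Solving many linear systems from scalar measurements

In this section and the next, $D$ is a sufficiently large dimension and
$$R=(\log D)^6 .$$
A *measurement* of a symmetric $D\times D$ matrix $W$ returns $\operatorname{tr}(EW)$ for an adaptively chosen matrix $E$. A matrix-vector product costs $D$ measurements.

### 3.1 The smallest eigenvalue

Let $W=GG^\top$, where $G$ is a $D\times(D+1)$ standard Gaussian matrix. We use three classical facts [16, 17].

* The density of $W$ on the positive semidefinite cone is proportional to $e^{-\operatorname{tr}W/2}$.
* $\Pr(\|W\|>9D)=o(1)$.
* For $1\le j<D$, a principal submatrix $W'$ of order $D-j$ satisfies $\mathbb E\operatorname{tr}(W'^{-1})=(D-j)/j$.

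Translating the cone by $tI$ in the first fact gives
$$\Pr(\lambda_{\min}(W)\ge t)=e^{-tD/2}.\tag{1}$$

**Lemma 4.** Any randomized algorithm that estimates $\lambda_{\min}(W)$ from at most $D^2/5$ measurements errs by more than $1/(2D)$ with probability at least $1/200$.

*Proof.* Fix the algorithm's coins, and reveal $\operatorname{tr}W$ for free. Given its trace, $W$ is uniform on a compact convex set. Each further measurement is a linear functional determined by the past. Conditioning a uniform law on such a functional gives the uniform law on a slice.

So, given the transcript, $W$ is uniform on the set $\mathcal K$ of positive semidefinite matrices consistent with it. Almost surely,
$$\dim\mathcal K\ge D(D+1)/2-D^2/5-1\ge D^2/4.$$

Suppose $\mathcal K$ contains a matrix $W_0$ with $\|W_0\|\le9D$. The dilation
$$X\mapsto X+\frac{X-W_0}{9D^2}$$
preserves all measurements and maps $\mathcal K\cap\{X\succeq I/D\}$ into $\mathcal K$. Comparing volumes gives
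$$\Pr\big(\lambda_{\min}(W)\ge1/D\mid\text{transcript}\big)\le\Big(1+\frac1{9D^2}\Big)^{-D^2/4}\le0.98 .$$

Let $\mathcal E$ be the event that such a $W_0$ exists and the output is at least $3/(2D)$. This event is determined by the transcript. If $\eta$ is the error probability, then (1) at $t=2/D$ gives $\Pr(\mathcal E)\ge e^{-1}-\eta-o(1)$.

On $\mathcal E\cap\{\lambda_{\min}(W)<1/D\}$ the algorithm errs. Hence $\eta\ge0.02\,(e^{-1}-\eta-o(1))$, which implies $\eta\ge1/200$. ∎

### 3.2 Puzzles and games

From now on, a *query* to a function $P$ is a pair $(y,v)$, and its answer is $(P(y),\langle\nabla P(y),v\rangle)$.

A *puzzle* is a pair $(P,g)$ of smooth functions on the same space, with $0\le g\le1$. A query *opens* the puzzle if $g(y)>0$. If it does not, then both $g$ and $\nabla g$ vanish at $y$.

A class of puzzles is *$T$-hard* if, for every randomized algorithm making at most $T$ queries to $P$, some puzzle in the class is opened with probability at most $1/2$.

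Let $\mathcal S$ be a family of sequences $((P_i,g_i))_{i=1}^n$ of puzzles. In the *game on $\mathcal S$*, an unknown sequence is fixed in advance and the player starts in stage $1$.

* A move in stage $i$ is a pair $(y,v)$. It returns the query answers for all $P_j$ and $g_j$ with $j\le i$.
* If the move opens puzzle $i$, then stage $i$ ends.
* The player wins when stage $n$ ends.

The game is *$T$-hard* if every randomized player making at most $T$ moves wins with probability less than $1/4$ on some sequence.

For a player with budget $T$, call a stage *short* if it is reached and completed in at most $2T/n$ moves. A winning run has at least $n/2$ short stages. Therefore, on any sequence,
$$\Pr(\text{win})\ge\frac14\quad\Longrightarrow\quad\frac1n\sum_{i=1}^n\Pr(\text{stage $i$ is short})\ge\frac18.\tag{2}$$

### 3.3 Linear-system puzzles

Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$ and $|\chi'|\le2$. Put $\pi_t(y)=\chi(\|y\|/t)\,y$. This map is the identity on the ball of radius $t$, and
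$$\|\pi_t\|\le2t,\qquad\|\nabla^r\pi_t\|\le Ct^{1-r}\quad(r=1,2,3).\tag{3}$$

Fix $m\ge R^2$. Fix also a polynomial $q$ of degree $O(\sqrt m\log R)$ with $|1-tq(t)|\le1/(2R)$ on $[1,m]$. For $I\preceq A\preceq mI$ and $\|b\|=R$, define on $\mathbb R^D$
$$Q_A(y)=\tfrac m2\|y\|^2-\tfrac12\chi(\|y\|/m)\,y^\top(mI-A)y,$$
$$P_{A,b}(y)=Q_A(y)-\langle b,\pi_{6R}(y)\rangle,\qquad g_{A,b}(y)=\chi\big(\|y-q(A)b\|/2\big).$$
A query to $P_{A,b}$ can be answered with two measurements of $A$. The *center* $c=q(A)b$ satisfies $\|Ac-b\|\le1/2$ and $\|c-A^{-1}b\|\le1/2$.

**Proposition 5.** Suppose $n\sqrt m\le D/R$. The game on all sequences $((P_{A,b_i},g_{A,b_i}))_{i=1}^n$ with a common matrix $A$ is $T$-hard for $T=nD\sqrt m/R$.

*Proof.* Suppose a player with budget $T$ wins with probability at least $1/4$ on every such sequence. We will contradict Lemma 4.

Write $k=\sqrt m$, so that $R\le k\le D/R$. Let $B=\lceil20000D/k\rceil$. A *batch* is a list of at most $B$ vectors. In Steps 1 and 2, $A$ is an arbitrary unknown matrix with $I\preceq A\preceq mI$.

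**Step 1: rough solutions.** We claim that, given a batch of vectors of norm $R$, we can find for each of them a vector $y$ with $\|y-A^{-1}b\|\le17$. The cost is $O(D^2/\log^3D)$ measurements, and the failure probability is $O(1/D)$.

Repeat the following round, with fresh randomness, on the vectors not yet solved.

1. Draw $i$ uniformly from $\{1,\dots,n\}$. Draw $b_1,\dots,b_{i-1}$ independently and uniformly from the unsolved vectors, and compute their centers. Simulate the player up to the start of stage $i$ and save its state. If stage $i$ is not reached, end the round.
2. For each unsolved $b$, resume from the saved state with $b_i=b$. Run at most $2T/n$ moves, answering $(0,0)$ for $g_i$. Record the queried points as candidates for $b$.
3. Draw a normalized Gaussian matrix $S$ with $O(\log D)$ rows, and compute $Sq(A)$. Mark $b$ as solved if one of its candidates satisfies $\|Sy-Sq(A)b\|\le8$, and keep that candidate.

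The simulation in item 2 is exact up to the first move that opens puzzle $i$. The saved state does not depend on $b_i$. Average (2) over independent uniform choices of $b_1,\dots,b_n$. It follows that, in expectation, at least $1/8$ of the unsolved vectors receive a candidate within distance $4$ of their center.

There are at most $2BT/n\le D^2$ candidates, and they are independent of $S$. By the Johnson–Lindenstrauss bound, $S$ preserves all their distances to their centers within a factor $2$, except with probability $D^{-2}$. In that event, a candidate within distance $4$ passes the test. A candidate that passes is within $16$ of its center, and hence within $17$ of $A^{-1}b$. So $O(\log D)$ rounds suffice, with failure probability $O(1/D)$.

The three items cost $O(T+nkD\log R)$, $O(BT/n)$ and $O(kD\log D\log R)$ measurements respectively. Each is $O(D^2\log^2D/R)$. Multiplying by the number of rounds proves the claim.

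**Step 2: accurate solutions.** Let $x$ be an approximate solution of $Ax=b$, with residual $r=b-Ax\ne0$. After rescaling $r$, Step 1 gives a vector $y$ such that $e=A^{-1}r-y$ has norm at most $17\|r\|/R$. Define
$$h=\big\lceil\sqrt{34m/R}\,\big\rceil,\qquad p(t)=\frac{m\,\big(1-\mathsf T_h(1-2t/m)\big)}{2h^2t}.$$
Since $\mathsf T_h(1)=1$ and $\mathsf T_h'(1)=h^2$, this is a polynomial with $p(0)=1$. It satisfies $|tp(t)|\le m/h^2$ on $[0,m]$.

Replace $x$ by
$$x+y+A^{-1}(I-p(A))(r-Ay).$$
Here $A^{-1}(I-p(A))$ is a polynomial in $A$, so the update takes $O(h)$ matrix-vector products. The new residual is $p(A)Ae$, which has norm at most $\|r\|/2$.

For a whole batch, these products cost $O(BhD)=O(D^2/\sqrt R)=O(D^2/\log^3D)$ measurements. Start from $x=0$ and repeat $O(\log D)$ times. This solves any batch to error $\|x-A^{-1}b\|\le D^{-20}\|b\|$ with $O(D^2/\log^2D)$ measurements. The failure probability is $O(\log D/D)$.

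**Step 3: the eigenvalue.** Let $W$ be as in Lemma 4. Put
$$\mu=18D/m,\qquad A=I+W/\mu.$$
If $\|W\|\le9D$, then $I\preceq A\preceq mI$.

Let $j=\lceil D/k\rceil$. By interlacing, the number of eigenvalues of $W$ that are at most $\mu$ is bounded by $j+\mu\operatorname{tr}(W'^{-1})$. This has expectation at most $20D/k$. So the number is at most $B$ with probability at least $0.999$.

By (1), $\lambda_{\min}(W)\le20/D$ with probability $1-e^{-10}$. Since $\mu\ge18R^2/D$, this implies $\lambda_1:=\lambda_{\min}(A)\le\sqrt2$. Assume that all these events hold.

Draw a $D\times B$ standard Gaussian matrix $\Xi$. With probability $1-o(1)$, its Frobenius norm is at most $D$. Let $J=\lceil12\log_2D\rceil$. Applying Step 2 a total of $J$ times gives a matrix $Z$ with
$$\|Z-A^{-J}\Xi\|\le2JD^{-19}\le2^{-J}.$$
Compute $WZ$, and output the least Rayleigh quotient of $W$ on the range of $Z$. The total cost is $O(D^2/\log D+BD)=o(D^2)$. If an assumed event fails, we still stop after $D^2/5$ measurements.

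To analyze the output, let the columns of $V$ be orthonormal eigenvectors of $W$ for all eigenvalues at most $\mu$, with a bottom eigenvector $v$ first. Then $V^\top\Xi$ is standard Gaussian and has no more rows than columns. With probability $1-O(1/D)$, its first row is at distance at least $1/D$ from the span of the others. In that event there is $\alpha$ with $V^\top\Xi\alpha=e_1$ and $\|\alpha\|\le D$.

On the orthogonal complement of the columns of $V$, we have $A\succeq2I$. Therefore
$$\|\lambda_1^JZ\alpha-v\|\le(\lambda_1/2)^J(D^2+D)=O(D^{-4}).$$
So the output is within $O(D^{-3})$ of $\lambda_{\min}(W)$. The total failure probability is at most $0.001+e^{-10}+o(1)<1/200$, contradicting Lemma 4. ∎

## 4. Turning a game into one smooth function

The puzzles below live on products of copies of $\mathbb R^D$. Write $y_0$ for the first block of $y$, and let $\Omega=\{y:\|y_0\|\le6R\}$.

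For $s,\Gamma\ge1$, call $(P,g)$ *$(s,\Gamma)$-regular with reference $P_*$* if the following five conditions hold.

* **(R1)** $\|\nabla^2P_*\|\le\Gamma m$, $\|\nabla^3P_*\|\le\Gamma$ and $\|\nabla^3(P-P_*)\|\le\Gamma$. For $r=0,1,2$,
$$\|\nabla^r(P-P_*)\|\le\Gamma\min\{m,s\}\,s^{2-r}.$$
* **(R2)** $\|\nabla g\|\le\Gamma$, and $\|\nabla^2g\|,\|\nabla^3g\|\le\Gamma/s$.
* **(R3)** $P(0)\le0$ and $P\ge-\Gamma s$. On $\Omega$, $|P-P_*|\le\Gamma s$.
* **(R4)** Outside $\Omega$, $\langle\nabla_{y_0}P,y_0\rangle>\|y_0\|$ and $\nabla_{y_0}g=0$.
* **(R5)** If $0\le\theta\le10s$ and $\|\nabla(P-\theta g)(y)\|\le1$, then $g(y)=1$.

The parameter $s$ controls the objective gap. Condition (R5) with $\theta=0$ says that every point with small gradient opens the puzzle.

**Lemma 6.** The puzzle $(P_{A,b},g_{A,b})$ is $(1,CR^2)$-regular with reference $Q_A$. Moreover,
$$\|\nabla^r(Q_A-Q_{mI})\|\le Cm^{3-r}\quad(0\le r\le3),\qquad|Q_A-Q_{mI}|\le18mR^2\ \text{ on }\Omega.\tag{4}$$

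*Proof.* We have $(Q_{mI}-Q_A)(y)=\frac12m^3F(y/m)$, where $F(y)=\chi(\|y\|)\,y^\top(I-A/m)y$. The derivatives of $F$ up to order three are bounded by absolute constants, and $0\le F(y)\le\|y\|^2$. This gives (4).

Conditions (R1)–(R3) follow from (3), (4), the definition of $g_{A,b}$, and $Q_A(y)\ge\|y\|^2/2$.

Since $\chi'\le0$, we have $\langle\nabla Q_A(y),y\rangle\ge y^\top Ay\ge\|y\|^2$. Since $|\chi(t)+t\chi'(t)|\le4$, it follows that
$$\langle\nabla P_{A,b}(y),y\rangle\ge(\|y\|-4R)\|y\|.$$
Also $g_{A,b}$ vanishes for $\|y\|\ge R+5$. This proves (R4).

By (R4), it suffices to check (R5) on $\Omega$. There, with $c=q(A)b$,
$$\nabla(P_{A,b}-\theta g_{A,b})(y)=(A+\theta'I)(y-c)+(Ac-b)$$
for some $\theta'\ge0$. This has norm at least $\|y-c\|-1/2$. If the norm is at most $1$, then $\|y-c\|\le3/2$, so $g_{A,b}(y)=1$. ∎

**Lemma 7 (composition).** There is an absolute constant $C_0$ with the following property. Let the game on a family $\mathcal S$ of length-$n$ sequences be $T$-hard, with $T\ge1$. Suppose that within each sequence all puzzles are $(s,\Gamma)$-regular with a common reference $P_*$. Suppose also that
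$$C_0\Gamma^2n\log(8nT)\le D.\tag{5}$$
Then, after adding one block $x\in\mathbb R^D$, there is a $T$-hard class of $(ns,C_0\Gamma)$-regular puzzles. Their references are the functions $P_*(y)+\|x\|^2/(2s)$.

*Proof.* **Construction.** Fix smooth nondecreasing functions $\vartheta,\psi,\phi$ with compactly supported derivatives, such that:

* $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=\pi/2$ on $[2,\infty)$;
* $\psi=0$ on $(-\infty,1/2]$ and $\psi'\ge1$ on $[1,2]$;
* $0\le\phi\le10$, and $\phi'\ge3$ on $[-1,1]$.

Put $\sigma=\sin^2\vartheta$. Let $K_1=C_1\Gamma$ and $K_2=C_2\Gamma$, where first $C_1$ and then $C_2$ are chosen as large absolute constants.

For a matrix $U$ with orthonormal columns $u_1,\dots,u_{2n}\in\mathbb R^D$, define
$$z=U^\top\pi_{K_2\sqrt n}(x/s),$$
$$w_i=(1-\sigma(z_i))\prod_{j<i}\sigma(z_j)\quad(i\le2n),\qquad w_{2n+1}=\prod_{j\le2n}\sigma(z_j).$$
The weights $w_i$ are nonnegative and sum to $1$.

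Extend a sequence in $\mathcal S$ by setting $P_i=P_n$ and $g_i\equiv1$ for $i>n$. These added puzzles are also regular. Define
$$X_1=\sum_{i\le2n+1}w_i\,(P_i-P_*)(y),\qquad X_2=s\sum_{i\le2n}w_i\,g_i(y)\phi(z_i),\qquad X_3=K_1s\sum_{i\le2n}\psi(z_i),$$
and
$$P^+(y,x)=P_*(y)+\frac{\|x\|^2}{2s}+X_1-X_2-X_3,\qquad g^+(y,x)=\frac1n\sum_{i=n+1}^{2n}\sigma(z_i).$$
The new class consists of all such pairs, over all sequences and all $U$.

**Derivatives of the weights.** By (3), $\|\nabla_x^rz\|\le Cs^{-r}n^{(1-r)/2}$ for $r=1,2,3$, uniformly in $K_2\ge1$. We claim that, for every unit direction $v$,
$$\sum_i|\partial_v^rw_i|\le Cs^{-r}\qquad(0\le r\le3).\tag{6}$$

For $\alpha\in\mathbb R^{2n}$, consider the unit vector $\Psi(\alpha)=\bigotimes_j(\cos\alpha_j,\sin\alpha_j)$. With independent random signs $\xi_j$,
$$\langle\Psi(\alpha+t\beta),\Psi(\alpha+t'\beta)\rangle=\prod_j\cos((t-t')\beta_j)=\mathbb E\cos\Big((t-t')\sum_j\xi_j\beta_j\Big).$$
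Differentiating $r\le3$ times in each of $t$ and $t'$ gives
$$\|\partial_\beta^r\Psi\|^2=\mathbb E\Big(\sum_j\xi_j\beta_j\Big)^{2r}\le15\|\beta\|^{2r}.$$
Now substitute $\alpha_j=\vartheta(z_j)$. By polarization and the chain rule, the $r$-th derivative of $\Psi$ in $x$ has norm at most $Cs^{-r}$.

Let $\Pi_i$ project onto the tensor coordinates whose first cosine factor is in position $i$. Let $\Pi_{2n+1}$ project onto the coordinate with no cosine factor. These projections are mutually orthogonal, and $w_i=\|\Pi_i\Psi\|^2$. Leibniz's rule and Cauchy–Schwarz give
$$\sum_i|\partial_v^rw_i|\le\sum_{j=0}^r\binom rj\|\partial_v^j\Psi\|\,\|\partial_v^{r-j}\Psi\|,$$
which proves (6).

**Conditions (R1)–(R4).** The chain rule gives $\|\nabla_x^r\phi(z_i)\|\le Cs^{-r}$. If $Y$ is either $\sum_i\psi(z_i)$ or $\sum_{i>n}\sigma(z_i)$, it also gives
$$|Y|\le Cn,\qquad\|\nabla Y\|\le C\sqrt n/s,\qquad\|\nabla^2Y\|\le C/s^2,\qquad\|\nabla^3Y\|\le C/s^3.\tag{7}$$
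Combine these with (6), (R1), (R2) and Leibniz's rule. The $r$-th derivatives in $(y,x)$ are at most $C\Gamma$ times the following entries.

| | $r=0$ | $r=1$ | $r=2$ | $r=3$ |
|---|---|---|---|---|
| $X_1$ | $\min\{m,s\}s^2$ | $\min\{m,s\}s$ | $\min\{m,s\}$ | $1$ |
| $X_2$ | $s$ | $s$ | $1$ | $1$ |
| $X_3$ | $ns$ | $\sqrt n$ | $1$ | $1$ |

This proves (R1) at scale $ns$, and (7) proves (R2).

Next, $P_*+X_1=\sum_iw_iP_i\ge-\Gamma s$, and $|X_1|\le\Gamma s$ on $\Omega$. Also $0\le X_2+X_3\le C\Gamma ns$ and $P^+(0)\le P_1(0)\le0$. This proves (R3).

Outside $\Omega$ we have $\nabla_{y_0}P^+=\sum_iw_i\nabla_{y_0}P_i$. Since $g^+$ does not depend on $y$, (R4) follows.

**Condition (R5).** Let $F=P^+-\theta g^+$ with $0\le\theta\le10ns$, and suppose $\|\nabla F(y,x)\|\le1$. By (R4), $y\in\Omega$. So (R3) and (6) give
$$\|\nabla_x(X_1-X_2)\|\le C'\Gamma,$$
where $C'$ does not depend on $C_1$ or $C_2$. By (7),
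$$\|x/s\|\le1+C'\Gamma+C(K_1+1)\sqrt n<K_2\sqrt n$$
when $C_2$ is large. Hence $z=U^\top x/s$ near this point. Since $\sigma'\ge0$,
$$\partial_{u_i}F\le z_i+\partial_{u_i}(X_1-X_2)-K_1\psi'(z_i).\tag{8}$$

If some $z_i$ lies in $[1,2]$, the right side is at most $2+C'\Gamma-K_1<-1$ when $C_1$ is large. This contradicts $\|\nabla F\|\le1$. So no $z_i$ lies in $[1,2]$, and the weights are locally constant.

Suppose some $z_i<1$, and take the least such $i$. Then $w_i=1$ locally, so
$$\nabla_yF=\nabla\big(P_i-s\phi(z_i)g_i\big)(y).$$
Condition (R5) for puzzle $i$ gives $g_i(y)=1$. Then (8) gives $\partial_{u_i}F\le z_i-\phi'(z_i)$. This is less than $-1$ both when $z_i<-1$ and when $-1\le z_i<1$, again a contradiction.

Hence every $z_i>2$, and $g^+=1$.

**Hardness.** Suppose an algorithm with at most $T$ queries opens every new puzzle with probability greater than $1/2$. We construct a player for the game on $\mathcal S$.

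The player draws $U$ uniformly and runs the algorithm. In stage $i$, it answers each query using the function
$$\frac{\|x\|^2}{2s}+\sum_{j<i}\Big[w_j\big(P_j-sg_j\phi(z_j)\big)-K_1s\psi(z_j)\Big]+\Big(\prod_{j<i}\sigma(z_j)\Big)\big(P_i-sg_i\phi(z_i)\big).\tag{9}$$
This takes one move, formed from the $y$-components of the query point and direction. The player stops if it wins.

Call a query in stage $i$ *bad* if $z_j\ge1/2$ for some $j\ge i$. Near a query that is not bad, (9) equals $P^+$ and $g^+=0$.

An answer in stage $i$ depends on $U$ only through $u_1,\dots,u_{i-1}$, unless the move ends that stage. In that case it may also depend on $u_i$. So, for a fixed sequence and each $j\le2n$, all queries made in stages at most $j$ are determined by the algorithm's coins and $u_1,\dots,u_{j-1}$.

Given these, $u_j$ is a uniform unit vector in a subspace of dimension at least $D-2n$. We also have $\|\pi_{K_2\sqrt n}\|\le2K_2\sqrt n$. The spherical cap bound and a union bound give
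$$\Pr(\text{some query is bad})\le2nT\exp\Big(-\frac{D-2n}{32K_2^2n}\Big)\le\frac14,$$
using (5) with $C_0$ large.

If no query is bad, the simulation agrees with the real run until the player wins or the algorithm stops. None of these queries opens $(P^+,g^+)$. So if the real run opens the puzzle, the player must have won.

The player therefore wins with probability greater than $1/4$ on every sequence. This contradicts the hardness of the game. ∎

**Lemma 8 (direct sum).** If a class $\mathcal P$ is $T$-hard, then the game on $\mathcal P^n$ is $(nT/16)$-hard.

*Proof.* Fix a player with budget $nT/16$, so that a short stage takes at most $T/8$ moves. We choose the puzzles in order.

Given the first $i-1$ puzzles, consider the following algorithm. It simulates the earlier stages, and then plays at most $T/8$ moves of stage $i$, answering $(0,0)$ for $g_i$. It needs queries only to $P_i$. The probability $p$ that it opens puzzle $i$ equals the probability that stage $i$ is short.

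Eight independent repetitions use at most $T$ queries. So some choice of puzzle $i$ has $1-(1-p)^8\le1/2$, and hence $p<1/8$. Later choices do not affect this probability. By (2), the player wins on the resulting sequence with probability less than $1/4$. ∎

## 5. Proof of Theorem 2

Set
$$D=\Big\lfloor\frac d{2a+3}\Big\rfloor,\qquad\Lambda=R^5=(\log D)^{30},\qquad D'=\frac D\Lambda,\qquad N'=\frac N{\Lambda^2}.$$
The hypothesis on $N$ gives $N'\ge1$ if $C\ge60$. Below, $c_a$ and $C_a$ are positive constants depending only on $a$, and $d$ is large in terms of $a$.

**Iterating the composition.** We will choose $m$ and positive integers $n_1,\dots,n_h\le D'$, with $h\le2a+2$, such that
$$R^2\le m\le R^2\kappa,\qquad n_1\sqrt m\le D',\qquad s:=n_1\cdots n_h\le N'.\tag{10}$$
If $h>1$, we also require $m\le n_1$.

Proposition 5 and Lemmas 6 and 7 give an $(n_1D\sqrt m/R)$-hard class of $(n_1,CR^2)$-regular puzzles. Their references are $Q_A(y)+\|x\|^2/2$.

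If $m\le n_1$, then (4) lets us replace all these references by the single function $Q_{mI}(y)+\|x\|^2/2$. This changes $\Gamma$ by a constant factor. Puzzles with different matrices can then be composed.

Apply Lemma 8 followed by Lemma 7 for each of $n_2,\dots,n_h$. We obtain a $T$-hard class of $(s,\Gamma)$-regular puzzles in dimension $(h+1)D\le d$, with
$$\Gamma\le C_aR^2,\qquad T=16^{1-h}\,sD\sqrt m/R.\tag{11}$$
At each level the hardness parameter is at most $d^{a+2}$. So the left side of (5) is at most $C_aR^4D'\log d=o(D)$, and (5) holds.

**Rescaling.** For a puzzle $(P,g)$ in the final class, let $f(x)=\Lambda P(x/\Lambda)$, ignoring any unused coordinates. By (R1), (R3), (10) and (11),
$$\|\nabla^2f\|\le\frac{2\Gamma m}\Lambda\le\kappa,\qquad\|\nabla^3f\|\le\frac{2\Gamma}{\Lambda^2}\le1,\qquad f(0)-\inf f\le\Lambda\Gamma s\le N.$$
So $f$ is admissible.

By (R5), $\|\nabla f(x)\|\le1$ implies $g(x/\Lambda)=1$. An algorithm that succeeds with probability $2/3$ can therefore open every puzzle with that probability, by querying its own output. Hence it needs more than $T-1$ queries.

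**Choosing the parameters.** Write $\Phi=\min\{d\sqrt\kappa N,\ d^2+d^{4/3}N\}$.

*Case 1: $N'\le D'^{2/3}$.* Take
$$h=1,\qquad n_1=\lfloor N'\rfloor,\qquad\sqrt m=\min\{R\sqrt\kappa,\ D'/n_1\}.$$
Since $D'/n_1\ge D'^{1/3}\ge R$, condition (10) holds. By (11),
$$T\ge c_a\min\{d\sqrt\kappa N,\ d^2\}/\Lambda^2.$$
In this case $d^{4/3}N\le\Lambda^2d^2$. So $T\ge c_a\Phi/\Lambda^4$.

*Case 2: $N'>D'^{2/3}$.* Take
$$h=2a+2,\qquad n_1=\lfloor D'^{2/3}\rfloor,\qquad m=\min\{R^2\kappa,\ n_1\},$$
and, for $j\ge2$,
$$n_j=\min\Big\{\lfloor D'\rfloor,\ \Big\lfloor\frac{N'}{n_1\cdots n_{j-1}}\Big\rfloor\Big\}.$$
Then (10) holds and $m\le n_1$. Since $\lfloor D'\rfloor\ge\sqrt d$ and $N'\le d^a$, the second entry of this minimum is selected at some level. Hence $s\ge N'/2$. By (11),
$$T\ge c_a\min\{d\sqrt\kappa N,\ d^{4/3}N\}/\Lambda^3.$$
In this case $N\ge d^{2/3}$, so $d^2\le d^{4/3}N$. Thus $T\ge c_a\Phi/\Lambda^3$.

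In both cases $T-1\ge\Phi/(\log d)^{121}$ for $d\ge d_0(a)$. This proves Theorem 2 with $C=121$. ∎
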